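\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[hcentering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Wp}{\dot W^{1,p}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Qs}{\mathscr{Q}^{\mathrm{sing}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
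\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\bub}{bub}

\title{The lifting of Sobolev mappings over principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a principal bundle $\mathcal P\to\mathcal N$ with compact base and compact
connected structure group, and for $1<p<m$, the mappings in
$\dot W^{1,p}(\mathbb R^m,\mathcal N)$ that have a lifting in
$\dot W^{1,p}(\mathbb R^m,\mathcal P)$ are characterised, and the least energy
of a lifting is determined up to a constant factor. The obstructions are the
topological singularities, the lack of suitably integrable primitives of the
Chern--Weil forms and, for integer $p$ only, the concentration of torsion
bubbles. When the base is simply connected, and either it is formal or $p<8$,
this gives a topological criterion for all mappings to have a lifting.
\end{abstract}

\maketitle
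\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The lifting problem}
Let $\pi\colon\cP\to\cN$ be a smooth principal bundle over a connected closed
manifold, whose structure group $G$ is a compact connected Lie group. By the
homotopy lifting property, every continuous map $u\colon\R^m\to\cN$ can be
written as $u=\pi\circ v$ with $v\colon\R^m\to\cP$ continuous. Basic examples are
the Hopf fibrations $\Sph^3\to\Sph^2$ and $\Sph^7\to\Sph^4$, the projections of
compact Lie groups onto their homogeneous spaces, and frame bundles, for which
$v$ is a moving frame along $u$.

We embed $\cN$ in some $\R^\nu$ and consider the \emph{homogeneous Sobolev space
of mappings}
\[
 \Wp(\R^m,\cN)=\bigl\{u\in W^{1,1}_{\mathrm{loc}}(\R^m,\R^\nu) :
 u\in\cN \text{ almost everywhere and } \D u\in L^p\bigr\},
\]
and similarly for other targets. A \emph{lifting} of $u\in\Wp(\R^m,\cN)$ is a map
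$v\in\Wp(\R^m,\cP)$ such that $\pi\circ v=u$. The \emph{lifting problem} asks
which mappings have one. Throughout,
\[
 1<p<m\qquad\text{and}\qquad \ell=\lfloor p\rfloor .
\]

For \emph{coverings}, the corresponding problem is well understood through the
works of Bethuel and Zheng \cite{BZ}, Bourgain, Brezis and Mironescu \cite{BBM},
Bethuel and Chiron \cite{BC}, and Mironescu and Van Schaftingen \cite{MVS}. The
lifting is then essentially unique, and the question is its regularity.

For \emph{fibres of positive dimension}, one has to choose among infinitely many
liftings. Bethuel and Chiron \cite{BC} formulated the problem for fibrations and
treated the Hopf fibration $\Sph^3\to\Sph^2$, for which they showed that liftings
need not exist when $2\le p<m$. In that case the group is abelian, and liftings
correspond to primitives in $L^p$ of the pull-back of the area form (see also
\cite{HR,AK}). For non-abelian groups, the Coulomb gauges and frames of
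\cite{Uh,He,MR,TT} rest on the smallness of a scale-invariant norm, which is not
available for a general map when $p<m$. The averaging method of Hardt and Lin
\cite{HL} can be applied to a singular section when $G$ is $(\ell-1)$-connected,
but a non-trivial compact Lie group is never $3$-connected. To our knowledge, no
characterisation of the mappings that have a lifting was available for general
groups. We give one for every $G$, every $\cN$ and every $p\in(1,m)$.

\subsection{Characterisation of the mappings that have a lifting}
We first fix some notation. Let $\varphi\in C^\infty_c(B_1)$ be non-negative with
integral $1$, and let $\delta>0$ be such that the nearest-point projection
$\Pi_{\cN}$ is smooth on the closed $\delta$-neighbourhood of $\cN$. For
$(x,t)\in\R^m\times(0,\infty)$ we set
\[
 V(x,t)=\int_{\R^m}u(x-ty)\,\varphi(y)\,\dd y,\qquad U=\Pi_{\cN}\circ V,
\]
the map $U$ being defined on the \emph{good set} $\{\dist(V,\cN)<\delta\}$. A
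\emph{coordinate $r$-cube} is a set $a+[0,\lambda]^I\subset\R^m$, where the cube
$[0,\lambda]^I$ is spanned by the coordinate directions in
$I\subseteq\{1,\dots,m\}$ and $\#I=r$. A property holds for \emph{almost every}
such cube if, for all $I$ and $\lambda$, it holds for almost every $a$. The
\emph{size} of a family $\mathscr A$ of coordinate cubes is
\begin{equation}\label{eq:size}
 \size\mathscr A=\sum_{k\in\Z}2^{-kp}\sum_I
 \mathcal L^m\bigl(\{a\in\R^m : a+[0,2^k]^I\in\mathscr A\}\bigr).
\end{equation}

There are three obstructions. The \emph{topological obstruction} comes from the
singularities of $u$. For almost every $(\ell+1)$-cube $\tau$, the maps
$U(\cdot,t)$ are defined on $\partial\tau$ for small $t$ and represent the
homotopy class of $u|_{\partial\tau}$ in the sense of \cite{Wh,BN}. The first
condition is:
\begin{enumerate}
\item[(T)] for almost every coordinate $(\ell+1)$-cube $\tau$, the bundle
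$U(\cdot,t)^*\cP$ is trivial over $\partial\tau$ for all small $t>0$.
\end{enumerate}

The \emph{analytical obstruction} comes from the characteristic forms. We fix a
connection on $\cP$ and a minimal system of homogeneous generators of the
invariant polynomials on the Lie algebra of $G$. Their Chern--Weil forms
$\omega_1,\dots,\omega_n$ are closed forms on $\cN$ of even degrees
$j_1,\dots,j_n$. The second condition is:
\begin{enumerate}
\item[(A)] whenever $j_i\le p$, there is a form $\eta_i\in L^{p/(j_i-1)}(\R^m)$
such that $\dd\eta_i=u^*\omega_i$ in the sense of distributions.
\end{enumerate}

The \emph{critical obstruction} comes from concentration. A coordinate
$\ell$-cube $\tau$ of edge-length $\lambda$ \emph{carries a bubble} if, for all
small $t>0$, the $\ell$-dimensional sphere $\partial(\tau\times[t,2\lambda])$
lies in the good set and $U^*\cP$ is non-trivial over it. Let $\bub(u)$ be the
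size of the family of cubes that carry a bubble. The third condition is:
\begin{enumerate}
\item[(B)] $\bub(u)<\infty$.
\end{enumerate}

\begin{theorem}\label{thm:main}
A mapping $u\in\Wp(\R^m,\cN)$ has a lifting if and only if it satisfies
\textup{(T)}, \textup{(A)} and \textup{(B)}.\\
Moreover, the infimum of $\int_{\R^m}|\D v|^p$ over its liftings $v$ is then
bounded from above and from below by constant multiples of
\begin{equation}\label{eq:main}
 \int_{\R^m}|\D u|^p
 +\sum_{j_i\le p}\ \inf_{\dd\eta_i=u^*\omega_i}\int_{\R^m}|\eta_i|^{\frac p{j_i-1}}
 +\bub(u).
\end{equation}
\end{theorem}

Here and below, constants may depend on $m$, $p$, the bundle and the choices
just made, but not on $u$. The criterion often simplifies. Let
$\partial_\ell\colon\pi_\ell(\cN)\to\pi_{\ell-1}(G)$ be the connecting
homomorphism of the bundle.

\begin{theorem}\label{thm:simple}
\begin{enumerate}[label=\textup{(\roman*)}]
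\item If $p\notin\Nat$, then \textup{(B)} always holds.
\item If the image of $\partial_\ell$ is torsion-free, then \textup{(A)} implies
\textup{(T)} and \textup{(B)}.
\item If $p\in\Nat$ and the image of $\partial_\ell$ is not torsion-free, then
some smooth map in $\Wp(\R^m,\cN)$ satisfies \textup{(T)} and \textup{(A)} but
not \textup{(B)}.
\end{enumerate}
In the cases \textup{(i)} and \textup{(ii)}, the term $\bub(u)$ can be removed
from \eqref{eq:main}.
\end{theorem}

For instance, $\pi_{\ell-1}(U(n))$ is torsion-free for $\ell\le2n$. Hence, given a
Hermitian vector bundle of rank $n$ over $\cN$ and $p<2n+1$, \emph{there is a
unitary frame of class $\Wp$ along $u$ if and only if each Chern form $u^*c_k$
with $2k\le p$ has a primitive in $L^{p/(2k-1)}$.} For $G=U(1)$ we recover the
criterion for the Hopf fibration. For $G=SO(n)$ with $n\ge3$ and $3\le p<4$, there
is no form of degree at most $p$ and $\pi_2(G)$ is trivial, so every mapping has
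a lifting although the fibre is not simply connected.

\subsection{Surjectivity}
The next result decides when every mapping has a lifting.

\begin{theorem}\label{thm:onto}
Assume that $\pi_*\colon\pi_\ell(\cP)\to\pi_\ell(\cN)$ is onto and that the real
characteristic classes of $\cP$ of positive degree at most $p$ vanish. Then every
$u\in\Wp(\R^m,\cN)$ has a lifting $v$ such that
\[
 \int_{\R^m}|\D v|^p\le C\int_{\R^m}|\D u|^p .
\]
Conversely, if every $u\in\Wp(\R^m,\cN)$ has a lifting, then the first assumption
holds. The second also holds provided that $\pi_1(\cN)$ is finite and that either
$p<8$ or the universal covering of $\cN$ is formal.
\end{theorem}

Formality is meant in the sense of rational homotopy theory \cite{FHT}. It holds
for simply connected compact symmetric spaces and K\"ahler manifolds. Some
assumption on $\pi_1(\cN)$ is needed. Indeed, if $p\ge2$, a map into a closed
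hyperbolic surface lifts to the hyperbolic plane \cite{BC}, which has a unit
vector field with bounded covariant derivative. The map thus lifts to the unit
tangent bundle, whose Euler class is not zero. We do not know whether formality
can be dispensed with when $p\ge8$, and we treat neither fractional spaces nor
bundles that are not principal.

\subsection{Construction of the lifting}
Our starting point is Van Schaftingen's solution of the problem of extension of
traces \cite{VS}. He keeps the map $U$ on most cubes of a dyadic decomposition of
the half-space. He controls the remaining singular cubes by averaging over the
decompositions, in such a way that $U$ extends continuously to a skeleton. He
then makes that extension quantitative face by face, because a finite homotopy
group leaves finitely many classes to be represented.

We apply this scheme to the composition of $u$ with a classifying map of the
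bundle. In other words, we extend the bundle $u^*\cP$ and its connection to the
half-space, even though $u$ itself may have no controlled extension. The homotopy
groups of the classifying space are not finite, and the primitives $\eta_i$ make
up for this. When the map is improved on the faces of dimension $r$, the homotopy
is chosen so that the primitive becomes bounded on these faces. The Chern--Weil
integrals over the faces of dimension $r+1$ are then bounded, which again leaves
finitely many classes. Such a rounding of primitives is familiar in quantitative
homotopy theory \cite{CDMW,Ma}.

The lifting is finally obtained by parallel transport from the top of the
half-space to its boundary. This is a non-abelian relative of the constructions
of phases for circle-valued maps in \cite{BB,Mi}. The transport sweeps the
singular set of the extension, of codimension $\ell+2$, onto a set of codimension
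$\ell+1>p$, which is compatible with the required integrability.

The estimates on cubes are given in \S\ref{sec:cubes}, the controlled extension
in \S\ref{sec:extension} and the transport in \S\ref{sec:transport}. They are
combined in \S\ref{sec:construction}. The necessity of the conditions is proved
in \S\ref{sec:necessity}, and Theorem~\ref{thm:onto} in \S\ref{sec:onto}.

\section{Estimates outside a controlled family of bad cubes}\label{sec:cubes}

\subsection{Good cubes and bad cubes}
Let $Mf$ denote the Hardy--Littlewood maximal function of $f$, and set
$\osc(x,t)=t\fint_{B_t(x)}|\D u|$. By the Poincar\'e inequality and the
boundedness of $\cN$,
\begin{equation}\label{eq:osc}
 \fint_{B_t(x)}|V(x,t)-u|+t\,|\D V(x,t)|\le C\min\{\osc(x,t),1\}.
\end{equation}
In particular $\dist(V,\cN)\le C\osc$. We also have
\begin{equation}\label{eq:max}
 \osc(x,t)\le C\,t\,M|\D u|(y)\qquad\text{whenever }|x-y|\le2\sqrt m\,t .
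\end{equation}
Hence, for $|\xi|\le1$ and $r\ge1$,
\begin{equation}\label{eq:vertical}
 \int_0^\infty|\D V(x+t\xi,t)|^{r+1}\,\dd t
 \le C\int_0^\infty\min\{M|\D u|(x),1/t\}^{r+1}\,\dd t
 \le C\,M|\D u|(x)^r .
\end{equation}

Let $\Gamma\colon\R^m\to[0,\infty]$ be a Borel function in $L^p$ such that
$\Gamma\ge M|\D u|$ everywhere. The \emph{tent} over a coordinate cube $\sigma$ of
edge-length $\lambda$ is
\[
 \widehat\sigma=\{(x,t) : 0<t\le2\lambda\text{ and }\dist(x,\sigma)\le\sqrt m\,t\}.
\]

\begin{lemma}\label{lem:tent}
If $\sigma$ is a coordinate $r$-cube with $r\ge1$, then
$\osc^r\le C\int_\sigma\Gamma^r$ on $\widehat\sigma$. If this integral is finite,
then $\osc(\cdot,t)\to0$ uniformly on $\sigma$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $(x,t)\in\widehat\sigma$ and let $z$ be the point of $\sigma$ closest to $x$.
The set $\sigma\cap B_t(z)$ has $r$-dimensional measure at least $ct^r$, so
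\eqref{eq:max} gives $\osc(x,t)^r\le C\int_{\sigma\cap B_t(z)}\Gamma^r$. Both
assertions follow, the second by the absolute continuity of the integral.
\end{proof}

Given $\varepsilon>0$, a coordinate $r$-cube $\sigma$ with $r\ge1$ is called
\emph{bad} if $\int_\sigma\Gamma^r>\varepsilon$. We always take for $\varepsilon$
a constant so small that the tent over a cube that is not bad lies in the good
set.

\begin{lemma}\label{lem:count}
If $1\le r<p$, the family of bad $r$-cubes has size at most
$C_\varepsilon\int_{\R^m}\Gamma^p$. The same holds for the family of
$(r+1)$-cubes that have a bad $r$-dimensional face.
\end{lemma}

This is a first-order counterpart of the averaging estimate of
\cite[Proposition~5.1]{VS}. The influence of a concentration of $\Gamma$ decays
by a factor $2^{-(p-r)}$ from one scale to the next.

\begin{proof}
Let $\Gamma_k=\Gamma$ where $2^{kr}\Gamma^r>\varepsilon/2$, and $\Gamma_k=0$
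elsewhere. If $\sigma=a+[0,2^k]^I$ is bad, then
$\int_\sigma\Gamma_k^r>\varepsilon/2$. By the Fubini theorem and the Chebyshev
inequality,the set of such $a$ has measure at most
$2^{kr+1}\varepsilon^{-1}\int\Gamma_k^r$. Finally,
\[
 \sum_{k\in\Z}2^{-k(p-r)}\int_{\R^m}\Gamma_k^r
 =\int_{\R^m}\Gamma^r\sum_{2^{kr}\Gamma^r>\varepsilon/2}2^{-k(p-r)}
 \le C_\varepsilon\int_{\R^m}\Gamma^p .
\]
The second assertion follows by translation invariance.
\end{proof}

\subsection{Periods and primitives}
We embed $G$ in a unitary group and let it act freely on a complex Stiefel
manifold $\cE$ which is $(m+\dim\cN+2)$-connected. The quotient $\cB=\cE/G$ is a
simply connected closed manifold, and there is a smooth map $g\colon\cN\to\cB$
such that $\cP\simeq g^*\cE\subseteq\cN\times\cE$. A lifting of $u$ thus amounts
to a lifting of $g\circ u$ to $\cE$. For $r\le m+1$ we have
$\pi_r(\cB)\simeq\pi_{r-1}(G)$, and $g_*$ is identified with the connecting
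homomorphism. A map $f\colon\Sph^\ell\to\cN$ pulls $\cP$ back to a trivial bundle
if and only if $g\circ f$ is null-homotopic.

We fix a connection on $\cE$ and can assume that the connection on $\cP$ is its
pull-back. Indeed, a change of connection adds an exact form $\dd\alpha_i$ to
$\omega_i$. It therefore adds $u^*\alpha_i$ to $\eta_i$, and
$|u^*\alpha_i|\le C|\D u|^{j_i-1}$. Here we use the standard fact, proved by
mollification, that
\begin{equation}\label{eq:commute}
 \dd(u^*\alpha)=u^*\dd\alpha\qquad\text{for smooth forms $\alpha$ of degree at
 most $p-1$.}
\end{equation}

We gather the Chern--Weil forms of $\cE$ associated with the generators with
$j_i=j$ into a closed form $\bar\omega^j$ on $\cB$ with values in $\R^{n_j}$,
where possibly $n_j=0$, and we set $\omega^j=g^*\bar\omega^j$. The real
cohomology of the classifying space of $G$ is freely generated by these
characteristic classes, and its homotopy groups are finitely generated. Hence
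(see \cite[\S15]{FHT}), for $1\le j\le\ell$,
\begin{equation}\label{eq:period}
 \begin{gathered}
 \text{the homomorphism }[f]\in\pi_j(\cB)\mapsto
 \int_{\Sph^j}f^*\bar\omega^j\in\R^{n_j}\\
 \text{has a finite kernel, and its image is a lattice of full rank.}
 \end{gathered}
\end{equation}

When (A) holds, we gather Borel representatives of the $\eta_i$ into forms
$\eta^j$ in the same way, and we take
\begin{equation}\label{eq:Gamma}
 \Gamma=M|\D u|+\sum_{j_i\le p}|\eta_i|^{\frac1{j_i-1}}\in L^p(\R^m).
\end{equation}
Let $2\le j\le\ell$ and let $\sigma$ be an oriented coordinate $(j-1)$-cube such
that $\int_\sigma\Gamma^{j-1}<\infty$ and $\sigma\times(0,t]$ lies in the good set.
We define
\[
 \beta^j(\sigma,t)=\int_\sigma\eta^j+\int_{\sigma\times(0,t)}U^*\omega^j ,
\]
and extend this additively to chains. Products with an interval are always
oriented with the interval as first factor. By \eqref{eq:vertical},
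\begin{equation}\label{eq:beta}
 |\beta^j(\sigma,t)|\le C\int_\sigma\Gamma^{j-1}.
\end{equation}

\begin{lemma}\label{lem:stokes}
Assume \textup{(A)} and let $2\le j\le\ell$. For almost every coordinate $j$-cube
$\tau$ and every $t$ such that $\tau\times(0,t]$ lies in the good set,
\[
 \int_\tau U(\cdot,t)^*\omega^j=\beta^j(\partial\tau,t).
\]
\end{lemma}

\begin{proof}
By mollification and the Fubini theorem,
$\int_{\partial\tau}\eta^j=\int_\tau u^*\omega^j$ for almost every $\tau$. We can
also assume that $\Gamma^j$ is integrable on $\tau$ and that almost every point of
$\tau$ is a Lebesgue point of $u$ and $\D u$. Dominated convergence then gives
$\int_\tau U(\cdot,s)^*\omega^j\to\int_\tau u^*\omega^j$ as $s\to0$. It remains to
apply the Stokes formula on $\tau\times[s,t]$ and to let $s\to0$.
\end{proof}

\section{From bounded primitives to a controlled extension}\label{sec:extension}

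Let $a\in\R^m$ and let $k_0<K$ be integers. We denote by $\mathscr G_k$ the set of
faces, of all dimensions, of the cubes $a+2^k(z+[0,1]^m)$ with $z\in\Z^m$. The slab
$\cK=\R^m\times[2^{k_0},2^{K+1}]$ is a cell complex with
\begin{itemize}
\item \emph{vertical cells} $\sigma\times[2^k,2^{k+1}]$, where
$\sigma\in\mathscr G_k$ and $k_0\le k\le K$,
\item \emph{horizontal cells} $\sigma\times\{2^{k+1}\}$, where
$\sigma\in\mathscr G_k$ and $k_0-1\le k\le K$.
\end{itemize}
Each cell is a cube whose boundary consists of a bounded number of cells of
comparable edge-length. We write $\cK^r$ for the $r$-skeleton and $\mathscr Q_k$
for the set of $(m+1)$-cells of edge-length $2^k$. Suppose that these cells are
divided into \emph{regular} and \emph{singular} ones. Let $\Qs_k$ be the set of
singular cubes in $\mathscr Q_k$, and let $R$ be the union of the regular cubes,
which is a subcomplex.

The \emph{dual skeleton} $L_\sigma$ of a cell $\sigma$ is its centre if
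$\dim\sigma=\ell+2$. In higher dimensions it is the cone, with vertex at the
centre of $\sigma$, over the dual skeletons of the cells of $\partial\sigma$. For
the $(m+1)$-cells $Q$, the sets $L_Q$ are thus homothetic copies of one finite
union of simplices of dimension $m-\ell-1$. Let $L$ be the union of the $L_Q$ over
the singular cubes.

A map is \emph{$\alpha$-controlled} on a cell if the product of its Lipschitz
constant there and of the edge-length is at most $\alpha$. Given a locally
Lipschitz map $W\colon\cK^\ell\to\cB$ and $2\le j\le\ell$, a \emph{primitive of
degree $j$} of $W$ is a cellular $(j-1)$-cochain $b^j$ with values in $\R^{n_j}$
such that
\[
 b^j(\partial\tau)=\int_\tau W^*\bar\omega^j\qquad\text{for every $j$-cell }\tau .
\]
If $H$ is a locally Lipschitz homotopy from $W$ to $W'$, then by the Stokes
formula a primitive of $W'$ is given by
\begin{equation}\label{eq:update}
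 \sigma\mapsto b^j(\sigma)+\int_{[0,1]\times\sigma}H^*\bar\omega^j .
\end{equation}
All maps and homotopies below are locally Lipschitz. Since $\cB$ is a smooth
manifold, this is no restriction in extension problems on polyhedra.

\begin{proposition}\label{prop:extension}
For every $\alpha>0$ there is $C>0$, independent of $a$, $k_0$, $K$ and $R$, with
the following property. Let $W\colon R\cup\cK^{\ell+1}\to\cB$ be
$\alpha$-controlled on the cells of $R$ and have, for $2\le j\le\ell$, a primitive
$b^j$ such that $|b^j|\le\alpha$ on the $(j-1)$-cells of $R$. Then $W|_R$ has an
extension $W'\colon R\cup(\cK\setminus L)\to\cB$, locally Lipschitz outside $L$,
such that inside every singular cube $Q$
\begin{equation}\label{eq:controlled}
 \Lip W'(z)\le\frac C{\dist(z,L_Q)} .
\end{equation}
\end{proposition}

Here $\Lip W'(z)$ is the pointwise Lipschitz constant. For a target with finite
homotopy groups no primitive is needed, and this is
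\cite[Proposition~3.1]{VS}. The following lemma extends
\cite[Lemmas~3.3 and~3.4]{VS} (see also \cite{FW}).

\begin{lemma}\label{lem:finite}
Let $1\le r\le\ell+1$ and $\alpha>0$. There is $\alpha'>0$ such that every
Lipschitz map $F\colon[0,1]^r\to\cB$ which is $\alpha$-Lipschitz on the boundary
has the same boundary values as some $\alpha'$-Lipschitz map $F'$. If $r\le\ell$
and $|\int F^*\bar\omega^r|\le\alpha$, then $F'$ can be taken homotopic to $F$
relatively to the boundary.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, finitely many boundary maps $f_1,\dots,f_N$ of
such maps $F$ suffice to approximate all the others uniformly, so closely that the
linear interpolation can be projected on $\cB$. The boundary map of $F$ is thus
joined to some $f_i$ by a homotopy with Lipschitz constant at most $C(\alpha)$.
Attaching this homotopy to $F$ as a collar gives an extension $F_1$ of $f_i$.

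The group $\pi_r(\cB)$ acts freely and transitively on the homotopy classes,
relative to the boundary, of extensions of $f_i$. This action shifts the integral
of $\bar\omega^r$ by the homomorphism \eqref{eq:period}. Under the additional
assumption we have $|\int F_1^*\bar\omega^r|\le C(\alpha)$, so $F_1$ belongs to one
of finitely many classes. We fix a Lipschitz representative of each of them, and
obtain $F'$ by attaching the reversed collar to the representative of the class
of $F_1$. For the first assertion, one Lipschitz extension of each $f_i$ suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extension}]
We show by induction on $r\in\{0,\dots,\ell\}$ that, after a homotopy which is
stationary on $R$ and with the primitives updated by \eqref{eq:update}, the
following holds for some constant $\alpha_r$. The map $W$ is
$\alpha_r$-controlled on all cells of dimension at most $r$ and, if
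$2\le r+1\le\ell$, we have $|b^{r+1}|\le\alpha_r$ on all $r$-cells. There is
nothing to prove for $r=0$.

Let $r\ge1$ and let $\sigma$ be an $r$-cell that is not contained in $R$. By
induction, $W$ is controlled on $\partial\sigma$. Moreover
$\int_\sigma W^*\bar\omega^r=b^r(\partial\sigma)$ is bounded if $r\ge2$, while
$n_1=0$. By Lemma~\ref{lem:finite} and scaling, there is a homotopy $H_\sigma$,
relative to $\partial\sigma$, from $W|_\sigma$ to a controlled map. If
$r+1\le\ell$, we can insert any element of $\pi_{r+1}(\cB)$ into $H_\sigma$ in a
small ball inside $[0,1]\times\sigma$. By \eqref{eq:period}, we can choose it so
that
\[
 \Bigl|b^{r+1}(\sigma)+\int_{[0,1]\times\sigma}H_\sigma^*\bar\omega^{r+1}\Bigr|
\]
is at most the covering radius of the lattice of periods. The maps $H_\sigma$ and
the stationary homotopy on $R\cup\cK^{r-1}$ extend to a homotopy on
$R\cup\cK^{\ell+1}$, by the homotopy extension property. The update
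\eqref{eq:update} does not change the primitives on $R$. This completes the
induction.

On the $(\ell+1)$-cells that are not in $R$, we replace $W$ by a controlled map
with the same boundary values, using the first assertion of
Lemma~\ref{lem:finite}. On each remaining cell $\sigma$, with centre $c$, taken in
order of increasing dimension, we set $W'(c+\rho(y-c))=W'(y)$ for
$y\in\partial\sigma$ and $0<\rho\le1$. This multiplies the pointwise Lipschitz
constant by at most $C/\rho$, whereas
$\dist(c+\rho(y-c),L_\sigma)=O(\rho\dist(y,L_\tau))$ for every cell
$\tau\subseteq\partial\sigma$ of dimension at least $\ell+2$, and
$\dist(c+\rho(y-c),L_\sigma)\le\rho\operatorname{diam}\sigma$. The estimate
\eqref{eq:controlled} follows by induction on the dimension.
\end{proof}

\section{From a controlled extension to a lifting}\label{sec:transport}

Since $p<m$, the Sobolev inequality gives a point $u_\infty\in\cN$ such that
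$u-u_\infty\in L^{mp/(m-p)}(\R^m)$. Hence $V(\cdot,t)\to u_\infty$ uniformly as
$t\to\infty$. We fix a smooth section $\varsigma$ of $\cE$ on a ball centred at
$g(u_\infty)$. By compactness, its Lipschitz constant can be bounded independently
of $u_\infty$. We take $K$ so large that $g\circ U(\cdot,t)$ is defined and takes
its values in the concentric ball of half the radius when $t\ge2^K$. We also fix
$\xi\in\R^m$ with $|\xi|\le1$ such that $(\xi,1)$ is parallel to none of the
simplices of $L_Q$. This is possible because they have finitely many directions.

\begin{proposition}\label{prop:transport}
Assume that $R$ lies in the good set, that $\Qs_K=\emptyset$ and that
\[
 S=\sum_{k=k_0}^K2^{k(m-p)}\,\#\Qs_k<\infty .
\]
Let $W'$ be an extension of $g\circ U|_R$ as in the conclusion of
Proposition~\ref{prop:extension}. Then there are $t\in(2^{k_0},2^{k_0+1})$ and a
lifting $v\in\Wp(\R^m,\cE)$ of $x\mapsto W'(x+t\xi,t)$ such that
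\[
 \int_{\R^m}|\D v|^p\le C\Bigl(\int_{\R^m}|\D u|^p+S\Bigr).
\]
\end{proposition}

The proof relies on the classical estimate of holonomy by area.

\begin{lemma}\label{lem:holonomy}
Let $\Phi\colon[0,1]\times[t,T]\to\cB$ be Lipschitz, with $\Phi(\cdot,T)$ in the
domain of $\varsigma$. Let $\widetilde\Phi(\theta,\cdot)$ be the horizontal lifting
of $\Phi(\theta,\cdot)$ which equals $\varsigma(\Phi(\theta,T))$ at time $T$. Then
\[
 |\widetilde\Phi(1,t)-\widetilde\Phi(0,t)|
 \le C\int_0^1\Bigl(|\partial_\theta\Phi(\theta,t)|+|\partial_\theta\Phi(\theta,T)|
 +\int_t^T|\partial_\theta\Phi|\,|\partial_s\Phi|\,\dd s\Bigr)\dd\theta .
\]
\end{lemma}

\begin{proof}
Assume first that $\Phi$ is smooth, and let $A$ be the connection form. Since
$A(\partial_s\widetilde\Phi)=0$, the structure equation shows that
$\partial_s\bigl(A(\partial_\theta\widetilde\Phi)\bigr)$ is the curvature evaluated
at $(\partial_s\widetilde\Phi,\partial_\theta\widetilde\Phi)$. The curvature being
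horizontal, this is bounded by $C|\partial_s\Phi||\partial_\theta\Phi|$. We
integrate in $s$ and use
$|\partial_\theta\widetilde\Phi|\le C(|A(\partial_\theta\widetilde\Phi)|
+|\partial_\theta\Phi|)$.

In general, we prolong $\Phi$ to a larger rectangle by composing with the
nearest-point projection on $[0,1]\times[t,T]$. We mollify, project on $\cB$ and
pass to the limit. This is legitimate because parallel transport is continuous
under uniform convergence of paths with bounded Lipschitz constants.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
We set $T=3\cdot2^{K-1}$, $\gamma_x(s)=(x+s\xi,s)$ and
$\Lambda(x,s)=\Lip W'(\gamma_x(s))$. By \eqref{eq:osc} and \eqref{eq:max}, we have
$\Lambda(x,s)\le C\,M|\D u|(x)$ when $\gamma_x(s)$ is interior to $R$. Since
$p<\ell+2$, we have $\int_Q\dist(\cdot,L_Q)^{-p}\le C2^{k(m+1-p)}$ for
$Q\in\mathscr Q_k$. By the maximal theorem, we can therefore choose
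$t\in(2^{k_0},2^{k_0+1})$ such that
\begin{equation}\label{eq:ends}
 \int_{\R^m}\Lambda(\cdot,t)^p+\Lambda(\cdot,T)^p
 \le C\Bigl(\int_{\R^m}|\D u|^p+S\Bigr).
\end{equation}

There are finitely many singular cubes, so the points $x$ for which $\gamma_x$
meets $L$ form a closed set $\Sigma$ of dimension at most $m-\ell-1\le m-2$. For
$x\notin\Sigma$, let $v(x)$ be the parallel transport of
$\varsigma(W'(\gamma_x(T)))$ along $W'\circ\gamma_x$ from time $T$ to time $t$. The
map $v$ is continuous outside $\Sigma$. Given $h\in\R^m$, the segment $[x,x+h]$
avoids $\Sigma$ for almost every $x$. Lemma~\ref{lem:holonomy} applied to
$\Phi(\theta,s)=W'(\gamma_{x+\theta h}(s))$ then gives
\[
 |v(x+h)-v(x)|\le C|h|\int_0^1J(x+\theta h)\,\dd\theta,\qquad
 J=\Lambda(\cdot,t)+\Lambda(\cdot,T)+\int_t^T\Lambda(\cdot,s)^2\,\dd s .
\]
As $p>1$, it follows that $\|\D v\|_{L^p}\le C\|J\|_{L^p}$.

It remains to estimate the last term of $J$. By \eqref{eq:vertical} with $r=1$ and
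\eqref{eq:controlled}, it is bounded almost everywhere by
\[
 C\,M|\D u|+C\sum_{Q\text{ singular}}h_Q,\qquad\text{where }
 h_Q(x)=\int_{\gamma_x^{-1}(Q)}\frac{\dd s}{\dist(\gamma_x(s),L_Q)^2}.
\]
Let $Q=Q'\times[2^k,2^{k+1}]$ and let $Z$ be the affine hull of a simplex of $L_Q$.
Since $(\xi,1)$ is not parallel to $Z$, the points $x$ whose line $\gamma_x$ meets
$Z$ form an affine subspace $Z'\subset\R^m$ of codimension $\ell+1$, and
\[
 \dist(\gamma_x(s),Z)^2\ge c\bigl(\dist(x,Z')^2+(s-s_x)^2\bigr)
\]
for some $s_x\in\R$. Thus $h_Q$ is bounded by a sum of boundedly many terms
$C/\dist(\cdot,Z')$. It is supported in the cube $Q^*$ concentric with $Q'$ and
five times larger. Fixing $q\in(p,\ell+1)$, we get
$\|h_Q\|_{L^q}\le C2^{k(m/q-1)}$. For every $\psi\ge0$, H\"older's inequality gives
\[
 \int_{\R^m}h_Q\psi\le C2^{k(m-1)}\Bigl(\fint_{Q^*}\psi^{q'}\Bigr)^{1/q'}
 \le C\int_{Q'}2^{-k}\,M(\psi^{q'})^{1/q'} .
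\]
Since $q'<p'$, duality and the maximal theorem yield
\[
 \Bigl\|\sum_Qh_Q\Bigr\|_{L^p}^p
 \le C\int_{\R^m}\Bigl(\sum_k\sum_{Q\in\Qs_k}2^{-k}\mathbf 1_{Q'}\Bigr)^p\le CS .
\]
In the last step we used that, almost everywhere, the double sum is at most twice
its largest term. Together with \eqref{eq:ends}, this proves the estimate.
\end{proof}

\section{Construction of the lifting}\label{sec:construction}

\begin{proof}[Proof of the sufficiency and of the upper bound in
Theorem~\ref{thm:main}]
Assume (T), (A) and (B), define $\Gamma$ by \eqref{eq:Gamma}, and set
$\mathsf E=\int\Gamma^p+\bub(u)$. By the maximal theorem, it suffices to find a
lifting with energy at most $C\mathsf E$.

\emph{Step 1: choice of the decomposition.}
A cube $Q'\times[2^k,2^{k+1}]\in\mathscr Q_k$ is declared singular if $Q'$
contains a face $\sigma\in\mathscr G_k\cup\mathscr G_{k-1}$ such that either
$1\le\dim\sigma<p$ and $\sigma$ is bad, or $\dim\sigma=\ell$ and $\sigma$ carries a
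bubble. Let $a$ be uniformly distributed in $[0,2^K)^m$. For $k\le K$, the mean
number of faces of $\mathscr G_k$ in a family $\mathscr A$ is
$2^{-km}\sum_I\mathcal L^m(\{a' : a'+[0,2^k]^I\in\mathscr A\})$. By
Lemma~\ref{lem:count} and \eqref{eq:size}, there is thus a constant $C_1$,
independent of $k_0$ and $K$, such that
\begin{equation}\label{eq:S}
 \sum_{k=k_0}^K2^{k(m-p)}\,\#\Qs_k\le C_1\mathsf E
\end{equation}
for a set of $a$ of positive measure. We take $K$ as in \S\ref{sec:transport} and
such that $2^{K(m-p)}>C_1\mathsf E$. Then \eqref{eq:S} forces $\Qs_K=\emptyset$.

Let $X^r$ be the $r$-skeleton of the finest grid $\mathscr G_{k_0-1}$. We choose
$a$ satisfying \eqref{eq:S} in such a way that $\int_{X^r}\Gamma^p<\infty$ for
$r\le\ell$, and that (T) and Lemma~\ref{lem:stokes} hold for all the faces of this
grid. Only finitely many $\ell$-faces of $X^\ell$ are bad. By
Lemma~\ref{lem:tent}, there is thus $t_0\in(0,2^{k_0})$ such that
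$X^\ell\times(0,t_0]$ lies in the good set.

A regular cube lies in the tent over any edge of its projection $Q'$, and this
edge is not bad because $p>1$. Hence $R$ lies in the good set, and by
\eqref{eq:osc} the map $g\circ U$ is $C$-controlled on its cells. Likewise, if the
projection $\sigma$ of a cell of $R$ has dimension at most $\ell-1$, then the
vertical segments joining this cell to $\sigma\times\{0\}$ lie in the good set.

\emph{Step 2: a topological extension.}
By (T), the map $g\circ U(\cdot,t_0)$ is null-homotopic on the boundary of every
$(\ell+1)$-face of the finest grid. Its restriction to $X^\ell$ thus extends to a
map $w\colon X^{\ell+1}\to\cB$. We define $W_0\colon\cK^{\ell+1}\to\cB$ by
$W_0(x,t)=w(x)$. For $2\le j\le\ell$, let $b_0^j$ vanish on the vertical cells, and
set $b_0^j(\sigma\times\{t\})=\beta^j(\sigma,t_0)$ on the horizontal ones. This is
a primitive of $W_0$. Indeed, the required identity is Lemma~\ref{lem:stokes} on
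horizontal cells, and both of its sides vanish on vertical cells.

On the cells of $R$ whose projection has dimension at most $\ell-1$, we define
\[
 H(\theta,x,t)=g\bigl(U(x,(1-\theta)t_0+\theta t)\bigr),\qquad\theta\in[0,1].
\]
The only other cells of $R\cap\cK^\ell$ are horizontal cells
$\tau\times\{2\lambda\}$, where $\tau$ is an $\ell$-cube of edge-length $\lambda$.
For such a cell, the maps $W_0$, $H$ and $g\circ U$ together form the restriction
of $g\circ U$ to $\partial(\tau\times[t_0,2\lambda])$. Since $\tau$ carries no
bubble and $\tau\times(0,t_0]$ lies in the good set, this restriction is
null-homotopic. Hence $H$ extends to a homotopy from $W_0$ to $g\circ U$ on
$R\cap\cK^\ell$, and then to a homotopy of $W_0$ on $\cK^{\ell+1}$. We let $W$ be
the final map of this homotopy on the cells that are not in $R$, and
$W=g\circ U$ on $R$.

Let $b^j$ be the primitives of $W$ given by \eqref{eq:update}. On a horizontal
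$(j-1)$-cell of $R$ we have $b^j(\sigma\times\{t\})=\beta^j(\sigma,t)$, which is
bounded by $C\varepsilon$ by \eqref{eq:beta}, since $1\le j-1<p$. On a vertical
$(j-1)$-cell of $R$ we have $b^j=0$, because $H$ factors there through a set of
dimension $j-1$.

\emph{Step 3: conclusion.}
Propositions~\ref{prop:extension} and~\ref{prop:transport} and \eqref{eq:S} give,
for every $k_0<K$, a number $t\in(2^{k_0},2^{k_0+1})$ and a map
$v_{k_0}\in\Wp(\R^m,\cE)$ with $\int|\D v_{k_0}|^p\le C\mathsf E$. Its projection on
$\cB$ equals $g(U(x+t\xi,t))$ outside a set of measure at most
$2^{k_0m}\#\Qs_{k_0}\le C_12^{k_0p}\mathsf E$. These projections therefore converge
locally in measure to $g\circ u$ as $k_0\to-\infty$. By the Rellich theorem and
lower semicontinuity, a subsequence of $v_{k_0}$ converges almost everywhere to a
lifting $v\in\Wp(\R^m,\cE)$ of $g\circ u$ with $\int|\D v|^p\le C\mathsf E$. The
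pair $(u,v)$ is the required lifting to $g^*\cE\simeq\cP$.
\end{proof}

\section{Necessity of the conditions}\label{sec:necessity}

We begin with a bound valid for all mappings. If an $\ell$-cube $\tau$ of
edge-length $\lambda$ is not bad, then $U$ is defined on $\tau\times(0,2\lambda]$,
so $\tau$ carries no bubble. Lemma~\ref{lem:count} with $\Gamma=M|\D u|$ thus gives
\begin{equation}\label{eq:nonint}
 \bub(u)\le C\int_{\R^m}|\D u|^p\qquad\text{if }p\notin\Nat .
\end{equation}

\begin{proof}[Proof of the necessity and of the lower bound in
Theorem~\ref{thm:main}]
Let $v$ be a lifting of $u$, so that $|\D u|\le C|\D v|$. The bundle $\pi^*\cP$ is
trivial, and hence $\pi^*\omega_i=\dd\Theta_i$ for a smooth form $\Theta_i$ on
$\cP$, the Chern--Simons form. If $j_i\le p$, then by \eqref{eq:commute} the form
$\eta_i=v^*\Theta_i$ is a primitive of $u^*\omega_i$, and
$|\eta_i|\le C|\D v|^{j_i-1}$. This proves (A) with the corresponding estimate.

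Define $\widetilde U$ and $\osc_v$ from $v$ as $U$ and $\osc$ were defined from $u$.
Where $\osc_v$ is small, both $U$ and $\widetilde U$ are defined, and by
\eqref{eq:osc}
\[
 |U(x,t)-\pi(\widetilde U(x,t))|
 \le\fint_{B_t(x)}|U(x,t)-u|+C\fint_{B_t(x)}|\widetilde U(x,t)-v|
 \le C\osc_v(x,t).
\]
On a sphere where $\osc_v$ is small enough, $U$ is therefore homotopic to
$\pi\circ\widetilde U$, and $U^*\cP$ is trivial. We apply Lemma~\ref{lem:tent} to
$v$, with $\Gamma=M|\D v|$. For almost every $(\ell+1)$-cube, $\Gamma^\ell$ is
integrable on its boundary, and (T) follows.

In view of \eqref{eq:nonint}, it remains to bound $\bub(u)$ when $p=\ell\ge2$. Let
$\tau$ be an $\ell$-cube of edge-length $\lambda$ such that
$\int_\tau\Gamma^\ell<\infty$ and none of its $(\ell-1)$-faces is bad. The tents
over these faces cover $\partial\tau\times(0,2\lambda]$ and
$\tau\times\{2\lambda\}$. If $\varepsilon$ is small enough, $\osc_v$ is thus small
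on $\partial(\tau\times[t,2\lambda])$ for small $t$, and $\tau$ carries no bubble.
Lemma~\ref{lem:count} with $r=\ell-1$ gives $\bub(u)\le C\int|\D v|^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
The assertion (i) is \eqref{eq:nonint}.

For (ii), the assumption and \eqref{eq:period} show that a map
$f\colon\Sph^\ell\to\cN$ pulls $\cP$ back to a trivial bundle as soon as
$|\int f^*\omega^\ell|<c_0$, for some constant $c_0>0$. If $n_\ell=0$, this holds
for every $f$ and there is nothing to prove. Otherwise $\ell\ge2$, and we take
$\Gamma$ as in \eqref{eq:Gamma}. Summing Lemma~\ref{lem:stokes} over the faces of
almost any $(\ell+1)$-cube $\tau$ gives
$\int_{\partial\tau}U(\cdot,t)^*\omega^\ell=0$ for small $t$, which proves (T).
Next, for almost every $\ell$-cube $\tau$ without bad $(\ell-1)$-faces and for
small $t$, Lemmas~\ref{lem:stokes} and~\ref{lem:tent}, \eqref{eq:osc} and
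\eqref{eq:beta} give
\[
 \Bigl|\int_{\partial(\tau\times[t,2\lambda])}U^*\omega^\ell\Bigr|
 =\Bigl|\int_\tau U(\cdot,2\lambda)^*\omega^\ell-\beta^\ell(\partial\tau,2\lambda)\Bigr|
 \le C\bigl(\varepsilon^{\frac\ell{\ell-1}}+\varepsilon\bigr).
\]
For small $\varepsilon$ such a cube carries no bubble, and
$\bub(u)\le C\int\Gamma^p$ by Lemma~\ref{lem:count}.

For (iii), let $f\colon\R^p\to\cN$ be smooth, equal to a constant $y_0$ outside
$B_1$, and such that $\partial_p[f]$ is a non-zero element of finite order. Then
$\int f^*\omega_i=0$ when $j_i=p$. Hence each $f^*\omega_i$ with $j_i\le p$ has a
smooth primitive $\zeta_i$ supported in a slightly larger ball. Set
\[
 \Psi(x)=(x_1,\dots,x_{p-1},x_p^2+\dots+x_m^2-4),\qquad u_\rho=f\circ(\Psi/\rho),
\]
for small $\rho>0$. The map $u_\rho$ equals $y_0$ outside a tube of radius $C\rho$
around the sphere $\Psi^{-1}(0)$. Its energy and the norms of the primitives
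$(\Psi/\rho)^*\zeta_i$ in $L^{p/(j_i-1)}$ are bounded independently of $\rho$.

Let $C_2\rho\le2^k\le1/C_2$, with $C_2$ large. Consider the cubes
$\tau=a+[0,2^k]^{\{1,\dots,p\}}$ whose centre lies within $2^k/10$ of a small fixed
piece of $\Psi^{-1}(0)$ around $2e_p$. The set of such $a$ has measure at least
$c2^{kp}$. The map $u_\rho|_\tau$ represents $\pm[f]$, and
$|V-y_0|\le C(\rho/2^k)^p$ on $\partial\tau\times(0,2^{k+1}]$ and on
$\tau\times\{2^{k+1}\}$. These cubes thus carry a bubble, and they contribute at
least $c\log(1/\rho)-C$ to $\bub(u_\rho)$.

Finally, let $u$ be equal to $u_{\rho_h}(2^h(x-10he_1))$ near the point $10he_1$, for
$h=1,2,\dots$, and to $y_0$ elsewhere. All the quantities in \eqref{eq:main} scale
by the factor $2^{-h(m-p)}$. Hence $u$ is a smooth map in $\Wp(\R^m,\cN)$ that
satisfies (T) and (A), while $\bub(u)=\infty$ if $\rho_h\to0$ fast enough.
\end{proof}

\section{Surjectivity and mappings without liftings}\label{sec:onto}

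To construct mappings that violate (A), we use the following consequence of the
main theorem of Berdnikov, Guth and Manin \cite{BGM}: \emph{if $\cX$ is a formal,
simply connected, closed Riemannian manifold of dimension $d$, then for
arbitrarily large $\lambda$ there are smooth $\lambda$-Lipschitz maps
$F_\lambda\colon\cX\to\cX$ with $|\deg F_\lambda|\ge\lambda^{d-1/8}$.} Their lower
bound is in fact $\lambda^d$ divided by a power of $\log\lambda$.

\begin{proposition}\label{prop:noprimitive}
Let $\omega$ be a closed form on $\cN$ of degree $j$, with $2\le j\le p$. Assume
that $\phi^*\omega$ is not exact for some smooth map $\phi\colon\cX\to\cN$, where
$\cX$ is as above. Then there is $u\in\Wp(\R^m,\cN)$, constant outside a bounded
set, such that $u^*\omega$ has no primitive in $L^{p/(j-1)}$.
\end{proposition}

\begin{proof}
By Poincar\'e duality, there is a closed form $\omega'$ on $\cX$ such that
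$\int\phi^*\omega\wedge\omega'=1$. We have
$\deg F_\lambda=\int F_\lambda^*\phi^*\omega\wedge F_\lambda^*\omega'$ and
$|F_\lambda^*\omega'|\le C\lambda^{d-j}$. The cohomology class of
$F_\lambda^*\phi^*\omega$ therefore has norm at least $c\lambda^{j-1/8}$. Since
$H_j(\cX;\R)$ is spanned by cycles made of finitely many smooth simplices, there is
a smooth simplex $\sigma\colon\Delta\to\cX$, with $\Delta\subset\R^j$, such that for
arbitrarily large $\lambda$
\begin{equation}\label{eq:flux}
 \Bigl|\int_\Delta(\phi\circ F_\lambda\circ\sigma)^*\omega\Bigr|\ge\lambda^{j-1/4}.
\end{equation}
Write $x=(x',x'')\in\R^j\times\R^{m-j}$ and $\Omega=\Delta\times B_1^{m-j}$. Let
$\Psi\colon\R^m\to\Delta$ be Lipschitz, equal to $x'$ on $\Omega$ and constant
outside a ball. We set $u_\lambda=\phi\circ F_\lambda\circ\sigma\circ\Psi$ on that
ball, and join its boundary value to a fixed point $y_0\in\cN$ by a geodesic on a
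surrounding annulus. Then $u_\lambda=y_0$ outside a fixed ball, and
$\int|\D u_\lambda|^p\le C\lambda^p$.

Suppose that $\dd\eta=u_\lambda^*\omega$ in $\Omega$. We test this equation against
$\chi(x')\psi(x'')\,\dd x''$. Here $\psi\in C_c^\infty(B_1^{m-j})$ is fixed with
integral $1$, and $\chi$ is a cut-off function on $\Delta$, equal to $1$ at distance
more than $\lambda^{-1/2}$ from $\partial\Delta$, with $|\D\chi|\le C\lambda^{1/2}$.
Since $|u_\lambda^*\omega|\le C\lambda^j$, \eqref{eq:flux} gives
\[
 \lambda^{j-1/4}\le C\lambda^{j-1/2}+C\lambda^{1/2}\int_\Omega|\eta| .
\]
By H\"older's inequality, for large $\lambda$,
\[
 \int_\Omega|\eta|^{\frac p{j-1}}\ge c\,\lambda^{p+\kappa},\qquad
 \kappa=\frac p{4(j-1)}>0 .
\]

We conclude by condensation of singularities, as in \cite{MoVS}. Under a dilation
by a factor $\rho$, this integral and the energy are both multiplied by
$\rho^{m-p}$. We choose $\lambda_h$ and $\rho_h$ such that
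$\lambda_h^\kappa\ge2^h$ and $\rho_h^{m-p}\lambda_h^p=2^{-h}$. The radii $\rho_h$ are
summable, so the dilated maps $u_{\lambda_h}$ can be placed on disjoint balls in a
bounded set. Extending by $y_0$ gives a map $u$ with finite energy. For any
primitive $\eta$ of $u^*\omega$, the integral of $|\eta|^{p/(j-1)}$ over each of
these balls is at least $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onto}]
Under the two assumptions, $\partial_\ell=0$ by the homotopy exact sequence, and
$\omega_i=\dd\alpha_i$ whenever $j_i\le p$. By \eqref{eq:commute}, (A) holds with
$\eta_i=u^*\alpha_i$, and $|\eta_i|\le C|\D u|^{j_i-1}$. The lifting and its
estimate follow from Theorems~\ref{thm:main} and~\ref{thm:simple}\,(ii).

Conversely, suppose first that $\partial_\ell[f]\ne0$ for a smooth map
$f\colon\Sph^\ell\to\cN$. By Sard's lemma, there is a smooth map
$\Psi\colon\R^m\to\R^{\ell+1}$ that has $0$ as a regular value, is a non-zero
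constant outside a ball, and equals $(x_1,\dots,x_{\ell+1})$ near the origin. Since
$p<\ell+1$, the map $u=f(\Psi/|\Psi|)$ belongs to $\Wp(\R^m,\cN)$. It violates (T) on
small cubes around the origin, and so it has no lifting.

Suppose next that $\pi_1(\cN)$ is finite and that a characteristic class of positive
degree at most $p$ does not vanish. Then some $\omega_i$ with $j_i\le p$ is not
exact, and neither is its pull-back to the compact universal covering
$\widetilde\cN$. It suffices to check the assumption of
Proposition~\ref{prop:noprimitive}, since the resulting map violates (A). If
$\widetilde\cN$ is formal, we take $\cX=\widetilde\cN$. If $p<8$, then
$j_i\in\{2,4,6\}$. When $j_i=2$, the Hurewicz theorem allows us to take
$\cX=\Sph^2$. When $j_i\in\{4,6\}$, Thom's theorem \cite{Th} gives a connected closed
oriented manifold $\cX$ of dimension $j_i$ and a map $\cX\to\widetilde\cN$ over which
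$\omega_i$ has non-zero integral. As $\widetilde\cN$ is simply connected, surgery on
circles makes $\cX$ simply connected without changing this integral. Simply
connected closed manifolds of dimension at most $6$ are formal \cite{Mil}, and the
proof is complete.
\end{proof}

\begin{remark}
Theorem~\ref{thm:onto} also holds with $\R^m$ replaced by a ball. Indeed, by
reflection and the opening technique of Brezis and Li \cite{BL}, every Sobolev map
on a ball is the restriction of a map in $\Wp(\R^m,\cN)$ with comparable energy. In
the other direction, both counterexamples can be rescaled to be constant outside a
smaller ball, and the arguments that exclude a lifting for them are local.
\end{remark}

\end{document}
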